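\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\MV}{MV}
\DeclareMathOperator{\Sp}{Sp}
\renewcommand{\O}{\mathrm{O}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Id}{\mathrm{Id}}

\title{Alexandrov--Fenchel inequalities for kinematic averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

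\begin{abstract}
The average of a mixed volume over a compact group of isometries is a continuous translation-invariant valuation. In general it does not satisfy the Alexandrov--Fenchel inequality.

We show that if the group is generated by reflections, then every such average is a limit of mixed volumes in spaces of higher dimension. For a finite reflection group it is itself a mixed volume. This gives Alexandrov--Fenchel and Brunn--Minkowski inequalities for kinematic integrals, and for the mean volume of the projections onto all subspaces with prescribed Jordan angles. In dimension at least four, each of the two inequalities characterizes reflection groups among the finite groups.

Using symplectic transvections instead of reflections, we prove the Alexandrov--Fenchel inequality for the mean volume of the projections onto the isotropic, or coisotropic, subspaces of a hermitian space. The result holds in every degree, whereas earlier inequalities for hermitian quermassintegrals were confined to degrees two and three.
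\end{abstract}

\maketitle

\section{Introduction}

\subsection{General background}

Let $V$ be a euclidean vector space of dimension $n$ with unit ball $B$, and let $\K(V)$ be the set of its non-empty compact convex subsets. We write $\MV$ for the mixed volume, $K[j]$ for $j$ copies of an argument $K$, and $\kappa_k$ for the volume of the $k$-dimensional unit ball. The {\it Alexandrov--Fenchel inequality} states that
\begin{displaymath}
\MV(K,L,C_3,\ldots,C_n)^2 \geq \MV(K,K,C_3,\ldots,C_n)\,\MV(L,L,C_3,\ldots,C_n)
\end{displaymath}
for all $K,L,C_3,\ldots,C_n \in \K(V)$. It implies the general {\it Brunn--Minkowski inequality}, which says that $K \mapsto \MV(K[k],C_{k+1},\ldots,C_n)^{1/k}$ is concave, and the isoperimetric inequalities between the intrinsic volumes. We refer to \cite[Chapters 5 and 7]{schneider} for these facts.

The valuations of integral geometry arise from mixed volumes by averaging. For $E$ in the Grassmannian $\Gr_k(V)$, let $\Pi_E$ be the orthogonal projection onto $E$ and set
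\begin{displaymath}
\phi_E(K_1,\ldots,K_k):=\MV(\Pi_E K_1,\ldots,\Pi_E K_k),
\end{displaymath}
where the mixed volume is computed in $E$. {\it Kubota's formula} reads
\begin{equation}\label{eq_kubota}
\frac{1}{\kappa_k}\int_{\Gr_k(V)} \phi_E(K_1,\ldots,K_k)\,dE=\frac{1}{\kappa_n}\MV(K_1,\ldots,K_k,B[n-k]).
\end{equation}
Here and below, compact groups and their orbits carry invariant probability measures. Similarly, the {\it additive kinematic formula} expresses the rotation sum integral $\int_{\O(n)}\vol(K+gL)\,dg$ in terms of intrinsic volumes. Thus, for the full orthogonal group, Hadwiger's theorem leads back to mixed volumes, and the inequalities above can be applied.

For a smaller group this argument is not available. Two examples are of particular interest. The first is the stabilizer $\O(p)\times\O(n-p)$ of a subspace. Its orbits in $\Gr_k(V)$ are labelled by {\it Jordan angles}. The same angles govern the classification of smooth rotation covariant flag area measures by Abardia-Ev\'equoz, Bernig and Dann \cite{abardia_bernig_dann}. Projection functions can be written as integrals against flag measures \cite{goodey_et_al}, but such representations do not by themselves give inequalities.

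The second example is the unitary group, whose orbits are labelled by {\it K\"ahler angles}. The averages of $\phi_E$ over these orbits are the {\it hermitian quermassintegrals}. They belong to the algebra of unitarily invariant valuations, whose kinematic formulas were found by Bernig and Fu \cite{bernig_fu}.

The basic difficulty is that the Alexandrov--Fenchel inequality is not stable under sums. If $E,F \subset \R^4$ are orthogonal $2$-planes, then $\phi_E+\phi_F$ violates it on a disc in $E$ and a disc in $F$. Nevertheless, Abardia and Wannerer \cite{abardia_wannerer} proved the inequality for hermitian quermassintegrals of degrees $2$ and $3$, under a restriction on the K\"ahler angle which admits isotropic subspaces and excludes complex lines. To our knowledge, higher degrees have remained open, except where the average is an intrinsic volume. Other extensions of the inequality concern Schur polynomials of convex bodies \cite{ross_suess_wannerer} and non-convex reference data \cite{brauner_ortega}.

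\subsection{Results of the present paper}

Our approach is to write averages as mixed volumes in larger spaces.

\begin{definition}
Let $k \geq 1$. A \emph{mixed volume functional} of degree $k$ on $V$ is a map $\phi:\K(V)^k \to \R$ of the form
\begin{equation}\label{eq_functional}
\phi(K_1,\ldots,K_k)=\MV(AK_1,\ldots,AK_k,C_1,\ldots,C_r),
\end{equation}
where $r \geq 0$, $A:V \to \R^{k+r}$ is linear and $C_1,\ldots,C_r \in \K(\R^{k+r})$. The set of these maps is denoted by $\M_k(V)$, and its closure with respect to pointwise convergence by $\Mb_k(V)$.
\end{definition}

For instance, $\phi_E \in \M_k(V)$. We abbreviate $\phi(K):=\phi(K[k])$, which is a translation-invariant valuation of degree $k$. The set $\Mb_k(V)$ is not convex in general. Its elements inherit the inequalities
\begin{align}
\phi(K,L,K_3,\ldots,K_k)^2 & \geq \phi(K,K,K_3,\ldots,K_k)\,\phi(L,L,K_3,\ldots,K_k), \label{eq_af}\\
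\phi(K+L)^{1/k} & \geq \phi(K)^{1/k}+\phi(L)^{1/k}. \label{eq_bm}
\end{align}

For a linear map $g$ we set $(\phi \circ g)(K_1,\ldots,K_k):=\phi(gK_1,\ldots,gK_k)$, and for a compact group $G \subset \O(V)$,
\begin{displaymath}
\phi^G:=\int_G \phi \circ g\,dg.
\end{displaymath}
A {\it reflection} always means an orthogonal reflection in a hyperplane. We call $G$ a {\it reflection group} if its reflections generate a dense subgroup. Examples are the finite Coxeter groups and the stabilizers $\O(p_1)\times\cdots\times\O(p_s)$ of partial flags.

\begin{maintheorem}[Averaging over reflection groups]\label{mainthm_reflection}
Let $G \subset \O(V)$ be a compact reflection group. If $\phi \in \Mb_k(V)$, then $\phi^G \in \Mb_k(V)$. In particular, $\phi^G$ satisfies \eqref{eq_af} and \eqref{eq_bm}.

If $G$ is finite and contains $N$ reflections, and if $\phi$ is given by \eqref{eq_functional}, then
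\begin{displaymath}
\phi^G(K_1,\ldots,K_k)=\MV(\tilde AK_1,\ldots,\tilde AK_k,C_1,\ldots,C_r,Z_1,\ldots,Z_N).
\end{displaymath}
Here the linear map $\tilde A:V \to \R^{k+r+N}$ and the (possibly degenerate) parallelograms $Z_1,\ldots,Z_N$ depend only on $A$ and $G$.
\end{maintheorem}

\begin{corollary}\label{cor_applications}
Let $G \subset \O(V)$ be a compact reflection group.
\begin{enumerate}
\item[(i)] For all $C_{k+1},\ldots,C_n \in \K(V)$, the functional
\begin{displaymath}
(K_1,\ldots,K_k) \mapsto \int_G \MV(K_1,\ldots,K_k,gC_{k+1},\ldots,gC_n)\,dg
\end{displaymath}
satisfies \eqref{eq_af} and \eqref{eq_bm}.
\item[(ii)] The same holds for the average of $\phi_F$ over all $F \in \Gr_k(V)$ which have prescribed Jordan angles with a fixed subspace.
\item[(iii)] The functions
\begin{align*}
(K,L) & \mapsto \left(\int_G \vol(K+gL)\,dg\right)^{\frac1n},\\
(K,L,C) & \mapsto \left(\int_G\int_V \vol\big((K \cap (gL+x))+C\big)\,dx\,dg\right)^{\frac{1}{2n}}
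\end{align*}
are jointly concave with respect to Minkowski addition.
\end{enumerate}
\end{corollary}

Among finite groups, the hypothesis of Theorem \ref{mainthm_reflection} cannot be weakened.

\begin{maintheorem}[Characterization of finite reflection groups]\label{mainthm_finite}
Let $n \geq 4$. For a finite group $G \subset \O(V)$, the following are equivalent.
\begin{enumerate}
\item[(i)] $G$ is generated by reflections.
\item[(ii)] For every $k$ and every $\phi \in \M_k(V)$, we have $\phi^G \in \M_k(V)$.
\item[(iii)] For every $C \in \K(V)$, the functional $(K,L) \mapsto \sum_{g \in G}\MV(K,L,gC[n-2])$ satisfies \eqref{eq_af}.
\item[(iv)] The function $(K,L) \mapsto \big(\sum_{g \in G}\vol(K+gL)\big)^{1/n}$ is concave.
\end{enumerate}
\end{maintheorem}

Let us turn to the hermitian case, where $V=\C^n$ has real dimension $2n$ and carries the symplectic form $\omega(x,y)=\langle ix,y\rangle$. A real subspace is {\it isotropic} if $\omega$ vanishes on it, and {\it coisotropic} if its orthogonal complement is isotropic. Let $\I_k \subset \Gr_k(\C^n)$ consist of the isotropic subspaces if $k \leq n$, and of the coisotropic subspaces if $k \geq n$. Each $\I_k$ is one $\U(n)$-orbit, and $\I_n$ is the Lagrangian Grassmannian. We define
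\begin{displaymath}
W_k:=\frac{1}{\kappa_k}\int_{\I_k}\phi_E\,dE, \quad 1 \leq k \leq 2n, \qquad W_0:=1.
\end{displaymath}
Then $W_k(B)=1$, and $W_1$ is half the mean width.

The unitary group contains no reflections. Indeed, the average over the complex subspaces of a given dimension violates \eqref{eq_af} in all non-trivial cases (Proposition \ref{prop_complex}). The orbits $\I_k$, however, are preserved by the non-compact group $\Sp(2n,\R)$, and we use its transvections in place of reflections.

\begin{maintheorem}[Hermitian quermassintegrals]\label{mainthm_hermitian}
For all $1 \leq k \leq 2n$ we have $W_k \in \Mb_k(\C^n)$. In particular, $W_k$ satisfies \eqref{eq_af} and \eqref{eq_bm} for arbitrary compact convex sets.
\end{maintheorem}

As in the euclidean case, this leads to a chain of sharp inequalities.

\begin{maintheorem}\label{mainthm_chain}
Let $n \geq 2$ and $K \in \K(\C^n)$. Then
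\begin{displaymath}
W_k(K)^2 \geq W_{k-1}(K)\,W_{k+1}(K), \quad 1 \leq k \leq n-1.
\end{displaymath}
Moreover, if $1 \leq j<k \leq n$, or if $j=1<k \leq 2n$, then
\begin{displaymath}
W_k(K)^{1/k} \leq W_j(K)^{1/j}.
\end{displaymath}
If $W_j(K)>0$, equality holds in the last inequality if and only if $K$ is a ball.
\end{maintheorem}

\begin{remark}
\begin{enumerate}
\item The lifting in Lemma \ref{lemma_shadow} is Shephard's description of shadow systems \cite{shephard}, which he used to prove a convexity property of mixed volumes. The idea of reaching an invariant measure through successive random reflections comes from the work of Marcus, Spielman and Srivastava \cite{mss} and of Hall, Puder and Sawin \cite{hall_puder_sawin} on real-rooted expected characteristic polynomials. For Lorentzian polynomials and transpositions of the variables, there is an analogous result by Br\"and\'en and Huh \cite{branden_huh}.
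\item Three questions are not settled here. We do not treat intermediate K\"ahler angles. We do not prove that balls minimize $W_k$ among bodies of given volume. Finally, Theorem \ref{mainthm_finite} does not extend verbatim to infinite groups, as $\mathrm{SO}(n)$ shows, and we do not classify the compact groups for which the averaged inequalities hold.
\end{enumerate}
\end{remark}

\subsection*{Plan of the paper}

In Section \ref{sec_functionals}, we show that $\Mb_k(V)$ is stable under certain sums of two terms, and we introduce an energy which will be used to iterate this operation.

In Section \ref{sec_reflection}, we prove Theorem \ref{mainthm_reflection} and its corollary.

In Section \ref{sec_finite}, we construct a simplex which detects finite groups that are not generated by reflections, and we deduce Theorem \ref{mainthm_finite}.

Theorems \ref{mainthm_hermitian} and \ref{mainthm_chain} are proved in Section \ref{sec_hermitian}.

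\section{Mixed volume functionals}\label{sec_functionals}

\subsection{Sums along a shadow system}

We begin with the properties that pass from mixed volumes to $\Mb_k(V)$.

\begin{proposition}\label{prop_basic}
Each $\phi \in \Mb_k(V)$ is non-negative, symmetric and continuous. In each argument it is Minkowski linear, translation-invariant and monotone. It satisfies \eqref{eq_bm} and, if $k \geq 2$, also \eqref{eq_af}. The sets $\M_k(V)$ and $\Mb_k(V)$ are stable under multiplication by positive numbers and under $\phi \mapsto \phi \circ g$ for linear $g:V \to V$.
\end{proposition}

\proof
For $\phi \in \M_k(V)$ these are classical properties of mixed volumes \cite[Sections 5.1, 7.3, 7.4]{schneider}. The last assertion follows by changing $A$. All properties except continuity are preserved by pointwise limits.

If $K_j$ and $K_j'$ have Hausdorff distance at most $\epsilon \leq 1$ for all $j$, then $K_j \subset K_j'+\epsilon B$ and $K_j' \subset K_j+\epsilon B$. By monotonicity and multilinearity, the values of $\phi$ on the two tuples differ by $O(\epsilon)$.
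\endproof

\begin{lemma}\label{lemma_shadow}
Let $e \in V$, $\ell \in V^*$ and $g_tx:=x+t\ell(x)e$. Let $s,t \in \R$ and $a,b>0$. Then the map
\begin{displaymath}
\phi \mapsto a\,\phi \circ g_s+b\,\phi \circ g_t
\end{displaymath}
preserves $\M_k(V)$ and $\Mb_k(V)$. If $\phi$ is given by \eqref{eq_functional}, then its image is
\begin{displaymath}
\MV(\tilde AK_1,\ldots,\tilde AK_k,C_1,\ldots,C_r,Z),
\end{displaymath}
where $\tilde A:V \to \R^{k+r+1}$ and the parallelogram $Z$ do not depend on $C_1,\ldots,C_r$.
\end{lemma}

\proof
Set $m:=k+r$ and identify $\R^m$ with $\R^m \times \{0\} \subset \R^{m+1}$. For a vector $w \in \R^{m+1}$ with last coordinate $1$, let $\pi_w:\R^{m+1} \to \R^m$ be the projection along $w$. Then
\begin{equation}\label{eq_projection}
(m+1)\MV(L_1,\ldots,L_m,[0,w])=\MV(\pi_wL_1,\ldots,\pi_wL_m).
\end{equation}
For $w=(0,1)$ this is the usual projection formula \cite[Section 5.3]{schneider}. The general case follows by applying a shear which fixes $\R^m$.

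Define $\tilde Ax:=(Ax,\ell(x))$ and $w_t:=(-tAe,1)$. Then $\pi_{w_t}\tilde A=Ag_t$ and $\pi_{w_t}C_j=C_j$. By \eqref{eq_projection},
\begin{displaymath}
(\phi \circ g_t)(K_1,\ldots,K_k)=(m+1)\MV(\tilde AK_1,\ldots,\tilde AK_k,C_1,\ldots,C_r,[0,w_t]).
\end{displaymath}
The right-hand side is Minkowski linear in the last argument. Hence we may take $Z:=(m+1)(a[0,w_s]+b[0,w_t])$.

The map in the statement is continuous for pointwise convergence, so it also preserves $\Mb_k(V)$.
\endproof

The reflection in the hyperplane orthogonal to a unit vector $e$ equals $g_1$ for $\ell=-2\langle e,\cdot\rangle$, while $g_0=\Id$. Thus $\phi \mapsto a\phi+b\,\phi \circ s$ preserves $\M_k(V)$ and $\Mb_k(V)$ for every reflection $s$.

\subsection{An energy on probability measures}\label{subsec_energy}

Let a compact Lie group $G$ act transitively on a manifold $X$. We decompose the real Hilbert space $L^2(X)$ into isotypic components,
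\begin{displaymath}
L^2(X)=\bigoplus_{j \geq 0}H_j,
\end{displaymath}
where $H_0$ consists of the constants. Each $H_j$ is a finite-dimensional space of smooth functions, and their sum is dense in $C(X)$. We write $\|\cdot\|$ for the $L^2$-norm. Choose $a_j>0$ such that $\|f\|_{C^4} \leq a_j\|f\|$ on $H_j$, and then $c_j>0$ such that $\sum_j c_ja_j^2<\infty$.

For a probability measure $\mu$ on $X$, define $\mu_j \in H_j$ by
\begin{displaymath}
\langle \mu_j,f\rangle=\int_X f\,d\mu, \quad f \in H_j.
\end{displaymath}
The functions $\mu_j$ determine $\mu$, and
\begin{equation}\label{eq_bounds}
\|\mu_j\| \leq a_j, \qquad \|\mu_j\|_{C^4} \leq a_j^2.
\end{equation}
The {\it energy}
\begin{displaymath}
\En(\mu):=\sum_{j \geq 1}c_j\|\mu_j\|^2
\end{displaymath}
is $G$-invariant. Since the series converges uniformly in $\mu$, it is weakly continuous. It vanishes only at the invariant probability measure.

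Suppose now that we are given functionals $\phi_x \in \Mb_k(V)$, $x \in X$, such that $x \mapsto \phi_x(K_1,\ldots,K_k)$ is continuous for all $K_1,\ldots,K_k$. Set $\phi_\mu:=\int_X \phi_x\,d\mu(x)$ and
\begin{equation}\label{eq_admissible}
\mathcal{P}:=\{\mu \text{ probability measure on } X \,:\, \phi_\mu \in \Mb_k(V)\}.
\end{equation}
This set contains the Dirac measures and is weakly closed, hence compact. Therefore $\En$ attains its minimum on $\mathcal{P}$. In both of our applications we will show that the minimizer is the invariant measure.

\section{Averaging over reflection groups}\label{sec_reflection}

\subsection{A factorization of the symmetrizer}

For finite groups, the invariant measure can be reached in finitely many steps. The following lemma belongs to the theory of intertwining operators for graded Hecke algebras \cite{lusztig}; for the symmetric group see also \cite{angel_holroyd}. We include a proof, using standard facts on root systems from \cite[Chapter 1]{humphreys}.

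\begin{lemma}\label{lemma_factorization}
Let $G \subset \O(V)$ be a finite reflection group with $N$ reflections. Then there are reflections $s_1,\ldots,s_N \in G$ and numbers $c,u_1,\ldots,u_N>0$ such that, in the group algebra $\R[G]$,
\begin{displaymath}
(1+u_Ns_N)\cdots(1+u_1s_1)=c\sum_{w \in G}w.
\end{displaymath}
\end{lemma}

\proof
We use roots of unit length and fix a system of simple roots. Let $s_\beta$ be the reflection with root $\beta$, and let $R(w)$ be the set of positive roots $\beta$ for which $w^{-1}\beta$ is negative. For $\lambda \in V$, define a linear map $D^\lambda:\R[G] \to \R[G] \otimes V$ by
\begin{displaymath}
D^\lambda(w):=w \otimes w\lambda-2\sum_{\beta \in R(w)}s_\beta w \otimes \beta.
\end{displaymath}
Let $\alpha$ be a simple root, $s:=s_\alpha$ and $u:=\langle\lambda,\alpha\rangle$. We claim that
\begin{equation}\label{eq_intertwining}
D^\lambda\big(x(1+us)\big)=D^{s\lambda}(x)(1+us), \quad x \in \R[G],
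\end{equation}
where on the right $1+us$ multiplies the first factor.

It is enough to consider $x=w$ and $x=ws$, where $\gamma:=w\alpha$ is positive. Then $R(ws)=R(w) \cup \{\gamma\}$, $s_\gamma ws=w$ and $ws\lambda=w\lambda-2u\gamma$. The terms with $\beta \in R(w)$ agree on both sides of \eqref{eq_intertwining}. For $x=w$ and $x=ws$ respectively, the remaining terms give the identities
\begin{align*}
w \otimes w\lambda+u\,ws \otimes ws\lambda-2u\,w \otimes \gamma & =(w+u\,ws) \otimes ws\lambda,\\
ws \otimes ws\lambda-2w \otimes \gamma+u\,w \otimes w\lambda & =(ws+u\,w) \otimes w\lambda-2(w+u\,ws) \otimes \gamma,
\end{align*}
both of which hold. This proves the claim.

Choose $\rho \in V$ with $\langle\rho,\alpha\rangle=1$ for all simple roots $\alpha$. Let $w_0=s_N\cdots s_1$ be a reduced expression of the longest element, where $s_j$ has the simple root $\alpha_j$. Set
\begin{displaymath}
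u_j:=\langle s_{j-1}\cdots s_1\rho,\alpha_j\rangle=\langle\rho,s_1\cdots s_{j-1}\alpha_j\rangle>0
\end{displaymath}
and $Y:=(1+u_Ns_N)\cdots(1+u_1s_1)$. Applying \eqref{eq_intertwining} $N$ times, we find
\begin{equation}\label{eq_eigenvector}
D^\rho(Y)=Y \otimes w_0\rho.
\end{equation}

For $\beta \in R(w)$, the element $s_\beta w$ is shorter than $w$. Hence an element $w$ of maximal length in the support of a non-zero solution of \eqref{eq_eigenvector} satisfies $w\rho=w_0\rho$, i.e. $w=w_0$. It follows that the solutions form a line. Up to a factor, $Y$ is thus independent of the reduced expression.

Every simple reflection can be chosen as $s_1$. Since $u_1=1$, we get $Ys=Y$ for all simple reflections $s$. Therefore $Y$ is a positive multiple of $\sum_w w$.
\endproof

\subsection{Proof of Theorem \ref{mainthm_reflection}}

We apply Subsection \ref{subsec_energy} to $X:=G$, with $G$ acting by right translations, and to $\phi_g:=\phi \circ g$. The continuity assumption holds by Proposition \ref{prop_basic}. Let $\mu$ minimize $\En$ on the set $\mathcal{P}$ from \eqref{eq_admissible}.

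Let $s \in G$ be a reflection and let $\mu'$ be the image of $\mu$ under $g \mapsto gs$. Then $\phi_{\mu'}=\phi_\mu \circ s$, so $\nu:=\frac12(\mu+\mu')$ belongs to $\mathcal{P}$ by Lemma \ref{lemma_shadow}. Since $\En(\mu')=\En(\mu)$, the parallelogram identity gives
\begin{displaymath}
\En(\nu)=\En(\mu)-\frac14\sum_{j \geq 1}c_j\|\mu_j-\mu_j'\|^2.
\end{displaymath}
By minimality, $\mu'=\mu$. Hence $\mu$ is invariant under a dense subgroup of $G$, and is therefore the Haar measure. This shows that $\phi^G \in \Mb_k(V)$.

Let $G$ be finite and $N \geq 1$, the case $N=0$ being trivial. By Lemma \ref{lemma_factorization}, a positive multiple of $\phi^G$ is obtained from $\phi$ by the operations $\psi \mapsto \psi+u_j\,\psi \circ s_j$, performed for $j=N,\ldots,1$. By Lemma \ref{lemma_shadow}, each of them adds one dimension and one parallelogram. The positive factor can be absorbed into one of the parallelograms. \hfill $\square$

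\subsection{Proof of Corollary \ref{cor_applications}}

\begin{enumerate}
\item[(i)] The functional equals $\phi^G$ for $\phi:=\MV(\,\cdot\,,\ldots,\cdot\,,C_{k+1},\ldots,C_n)$.

\item[(ii)] Let $E$ be the fixed subspace. The subspaces having given Jordan angles with $E$ form one orbit of $\O(E)\times\O(E^\perp)$, see \cite[Section 4]{abardia_bernig_dann}. This group is generated by reflections, and $\phi_F \circ g=\phi_{g^{-1}F}$ for orthogonal $g$.

\item[(iii)] Define $A:V^2 \to V$ by $A(x,y):=x+y$, and let $\phi \in \M_n(V^2)$ be given by \eqref{eq_functional} with $r=0$. Then $\phi(K \times L)=\vol(K+L)$. Letting $G$ act on the second factor, we obtain a reflection group in $\O(V^2)$. It remains to apply \eqref{eq_bm} for the average of $\phi$ to product bodies.

For the second function we argue in the same way with $A:V^3 \to V^2$, $A(x,y,z):=(x+z,x-y)$. By Fubini's theorem,
\begin{displaymath}
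\vol_{2n}\big(A(K \times L \times C)\big)=\int_V \vol\big((K \cap (L+x))+C\big)\,dx,
\end{displaymath}
where an empty intersection contributes zero. \hfill $\square$
\end{enumerate}

\section{Finite groups which are not generated by reflections}\label{sec_finite}

\subsection{Simplices in general position}

Let $P \subset V$ be an $n$-simplex with outer facet normals $v_0,\ldots,v_n$, not necessarily of unit length. Let $\Gamma(P)$ be the set of unit vectors lying in one of the cones $\R_{\geq 0}v_a+\R_{\geq 0}v_b$, $a \neq b$. These are the normal cones of the $(n-2)$-faces. Hence the area measures $S_{n-2}(P,\cdot)$ and $S_{n-1}(P,\cdot)$ are concentrated on $\Gamma(P)$, see \cite[Section 4.2]{schneider}.

\begin{lemma}\label{lemma_simplex}
Let $n \geq 4$ and let $G \subset \O(V)$ be finite. There is an $n$-simplex $P$ such that $\Gamma(P) \cap h\Gamma(P)=\emptyset$ for each $h \in G$ which is neither the identity nor a reflection.
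\end{lemma}

\proof
The tuples $(v_0,\ldots,v_n)$ of outer normals of simplices form a non-empty open subset of $V^{n+1}$. We call a property generic if it holds on a non-empty Zariski open subset of $V^{n+1}$. Fix $h$ as in the statement and indices $a \neq b$, $c \neq d$. It suffices to show that generically
\begin{equation}\label{eq_relation}
x_1v_a+x_2v_b=h(x_3v_c+x_4v_d), \quad x_1,\ldots,x_4 \geq 0,
\end{equation}
has only the trivial solution. If the four indices are distinct, then $v_a,v_b,hv_c,hv_d$ are generically independent. We may thus assume that at most three indices occur.

Suppose first that $-h$ is the identity or a reflection. Let $H$ be a hyperplane fixed pointwise by $-h$. Then \eqref{eq_relation} implies
\begin{displaymath}
\Pi_H(x_1v_a+x_2v_b+x_3v_c+x_4v_d)=0.
\end{displaymath}
Since $\dim H \geq 3$, the projections of the distinct vectors among these are generically independent. As the $x_j$ are non-negative, they all vanish.

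In the remaining case, we claim that there are $v,w \in V$ such that $v,w,hv,hw$ are independent. In the normal form of $h$, let $q$ be the number of rotation planes without real eigenvalues, and let $m_\pm$ be the multiplicity of the eigenvalue $\pm1$. If $q+\min\{m_+,m_-\} \geq 2$, there are two mutually orthogonal invariant planes on which $h$ is not a scalar. We choose $v$ in the first and $w$ in the second, neither of them an eigenvector.

Otherwise $q=1$, because neither $h$ nor $-h$ is the identity or a reflection. Then $h=\epsilon\,\Id$, $\epsilon=\pm1$, on the orthogonal complement of the rotation plane $U$. Choose $v,w$ with independent components in $U$ and independent components in $U^\perp$. The vectors $(h-\epsilon)v$ and $(h-\epsilon)w$ span $U$, and the claim follows.

Whatever the coincidences among the indices, we can assign values with $\{v_a,v_b\}=\{v_c,v_d\}=\{v,w\}$. Hence $v_a,v_b,hv_c,hv_d$ are generically independent.
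\endproof

\subsection{Proof of Theorem \ref{mainthm_finite}}

By Theorem \ref{mainthm_reflection} and Corollary \ref{cor_applications}, (i) implies (ii) and (iv). By Proposition \ref{prop_basic}, (ii) implies (iii). Let $G_0$ be the subgroup generated by the reflections of $G$, and assume that $G_0 \neq G$. We show that (iii) and (iv) both fail.

Take $P$ as in Lemma \ref{lemma_simplex}. The compact sets
\begin{displaymath}
\Gamma_0:=\bigcup_{g \in G_0}g\Gamma(P), \qquad \Gamma_1:=\bigcup_{g \in G \setminus G_0}g\Gamma(P)
\end{displaymath}
are disjoint. Let $f$ be a smooth function on the unit sphere which equals $1/|G_0|$ on $\Gamma_0$ and $-1/|G \setminus G_0|$ on $\Gamma_1$. Then $f$ has a constant value $f_g \neq 0$ on each $g\Gamma(P)$, and $\sum_{g \in G}f_g=0$.

Every smooth function on the sphere is a difference of smooth support functions, so mixed volumes extend multilinearly to such arguments. The constant function $1$ corresponds to $B$. A body $L$ with smooth support function is a Minkowski summand of a ball. Hence the mixed area measure $S(L,gP[n-2],\cdot)$ is bounded by a multiple of $S_{n-2}(gP,\cdot)$, and is concentrated on $g\Gamma(P)$. Consequently, the symmetric bilinear form $\MV(\cdot,\cdot,gP[n-2])$ on smooth functions depends only on their restrictions to $g\Gamma(P)$. The same is true for $\MV(\cdot,gP[n-1])$.

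Setting $Q:=\sum_{g}\MV(\cdot,\cdot,gP[n-2])$, we obtain
\begin{align*}
Q(f,1) & =0, \qquad \sum_{g}\MV(f,gP[n-1])=0,\\
Q(f,f) & =\MV(B,B,P[n-2])\sum_{g}f_g^2>0.
\end{align*}
For small $|\epsilon|$, the function $1+\epsilon f$ is the support function of a body $K_\epsilon$. If $\epsilon \neq 0$, then
\begin{displaymath}
Q(K_\epsilon,B)^2=Q(B,B)^2<Q(K_\epsilon,K_\epsilon)\,Q(B,B).
\end{displaymath}
Thus (iii) fails.

Next, let $F_t(\epsilon):=\sum_g\vol(K_\epsilon+t\,gP)$. As $t \to \infty$, we have
\begin{align*}
F_t(0) & =|G|\vol(P)\,t^n+O(t^{n-1}),\\
F_t'(0) & =O(t^{n-2}),\\
F_t''(0) & =n(n-1)Q(f,f)\,t^{n-2}+O(t^{n-3}).
\end{align*}
Concavity of $F_t^{1/n}$ would require $F_t(0)F_t''(0) \leq (1-\frac1n)F_t'(0)^2$, which is false for large $t$. Thus (iv) fails. \hfill $\square$

\section{Hermitian quermassintegrals}\label{sec_hermitian}

\subsection{Symplectic transvections}

Fix $1 \leq k \leq 2n$ and set $X:=\I_k$. For a unit vector $e \in \C^n$ and $t \in \R$, let
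\begin{displaymath}
\tau_{e,t}x:=x+t\,\omega(e,x)e.
\end{displaymath}
These maps generate the real symplectic group $\Sp(2n,\R)$, which acts transitively on $X$ by Witt's theorem, see \cite[Chapter III]{artin}. The euclidean adjoint of $\tau_{e,t}$ is $\tau_{e,t}^*=\tau_{ie,-t}$.

For an invertible real linear map $g$ and $E \in \Gr_k(\C^n)$, let $J(g,E)$ be the factor by which $g$ multiplies the $k$-dimensional volume on $E$. The map $\Pi_Eg^*$ has kernel $(gE)^\perp$, and its restriction to $gE$ has Jacobian $J(g,E)$. Hence
\begin{equation}\label{eq_transformation}
\phi_E \circ g^*=J(g,E)\,\phi_{gE}.
\end{equation}
This suggests considering the operators on $C^\infty(X)$ given by
\begin{displaymath}
(U_{e,t}f)(E):=J(\tau_{e,t},E)\,f(\tau_{e,t}E).
\end{displaymath}
For fixed $e$ they form a one-parameter group. Its generator has the form $D_e=Y_e+b_e$, where $Y_e$ is the vector field of the flow $E \mapsto \tau_{e,t}E$ and $b_e$ is a smooth function. By Taylor's formula,
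\begin{equation}\label{eq_taylor}
M_{e,t}f:=\frac12(U_{e,t}f+U_{e,-t}f)=f+\frac{t^2}{2}D_e^2f+O(t^4\|f\|_{C^4}),
\end{equation}
uniformly on $X$, in $e$, and for $|t| \leq 1$.

We average over the unit sphere and define
\begin{displaymath}
\Delta:=\int_{S^{2n-1}}D_e^2\,de.
\end{displaymath}
Since $g\tau_{e,t}g^{-1}=\tau_{ge,t}$ for $g \in \U(n)$, the operator $\Delta$ commutes with $\U(n)$. In particular, $\Delta1$ is a constant $\lambda$. Set $L:=\Delta-\lambda$.

\begin{lemma}\label{lemma_dissipative}
For each real $f \in C^\infty(X)$ we have $\langle Lf,f\rangle \leq 0$, with equality only if $f$ is constant.
\end{lemma}

\proof
The functional $f \mapsto \int_XLf\,dE$ is $\U(n)$-invariant. It is therefore a multiple of the integral over $X$. It vanishes on the constants, and hence identically.

The operator $D_e^2$ differs from $Y_e^2$ by terms of order at most one. Thus
\begin{displaymath}
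D_e^2(f^2)-2fD_e^2f+f^2D_e^21=2(Y_ef)^2.
\end{displaymath}
Averaging over $e$ yields $L(f^2)-2fLf=2\int(Y_ef)^2\,de$. Integrating over $X$, we obtain
\begin{displaymath}
\langle Lf,f\rangle=-\int_X\int_{S^{2n-1}}(Y_ef)^2\,de\,dE \leq 0.
\end{displaymath}
If equality holds, then $f$ is invariant under all $\tau_{e,t}$. It is then invariant under $\Sp(2n,\R)$, hence constant.
\endproof

\subsection{Proof of Theorem \ref{mainthm_hermitian}}

We apply Subsection \ref{subsec_energy} to the action of $\U(n)$ on $X$ and to the functionals $\phi_E$, $E \in X$. Let $\mu$ minimize $\En$ on the set $\mathcal{P}$ from \eqref{eq_admissible}. We have to show that $\mu_j=0$ for all $j \geq 1$.

Fix $e$ and $t$, and define a probability measure $\nu$ on $X$ by
\begin{displaymath}
\int_Xf\,d\nu:=\frac{\int_XM_{e,t}f\,d\mu}{\int_XM_{e,t}1\,d\mu}.
\end{displaymath}
By \eqref{eq_transformation}, the functional $\phi_\nu$ is a positive multiple of
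\begin{displaymath}
\phi_\mu \circ \tau_{ie,-t}+\phi_\mu \circ \tau_{ie,t}.
\end{displaymath}
Hence $\nu \in \mathcal{P}$ by Lemma \ref{lemma_shadow}.

By \eqref{eq_taylor}, for $f \in C^\infty(X)$,
\begin{displaymath}
\int_Xf\,d(\nu-\mu)=\frac{t^2}{2}\Lambda_e(f)+O(t^4\|f\|_{C^4}),
\end{displaymath}
where
\begin{displaymath}
\Lambda_e(f):=\int_XD_e^2f\,d\mu-\int_XD_e^21\,d\mu\int_Xf\,d\mu.
\end{displaymath}
Together with \eqref{eq_bounds} this gives, uniformly in $j$,
\begin{displaymath}
\|\nu_j-\mu_j\|=O(t^2a_j), \qquad \langle\nu_j-\mu_j,\mu_j\rangle=\frac{t^2}{2}\Lambda_e(\mu_j)+O(t^4a_j^2).
\end{displaymath}
Since $\sum_jc_ja_j^2<\infty$, it follows that
\begin{displaymath}
\En(\nu)=\En(\mu)+t^2\sum_{j \geq 1}c_j\Lambda_e(\mu_j)+O(t^4).
\end{displaymath}
By minimality of $\mu$, the last sum is non-negative for every $e$.

This sum converges uniformly in $e$, so we may average it term by term. The operator $L$ commutes with $\U(n)$ and hence preserves $H_j$. We obtain
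\begin{displaymath}
0 \leq \sum_{j \geq 1}c_j\int_XL\mu_j\,d\mu=\sum_{j \geq 1}c_j\langle L\mu_j,\mu_j\rangle.
\end{displaymath}
By Lemma \ref{lemma_dissipative}, each $\mu_j$ with $j \geq 1$ is constant, hence zero. Thus $\mu$ is the invariant measure, and $\kappa_kW_k=\phi_\mu \in \Mb_k(\C^n)$. \hfill $\square$

\subsection{Proof of Theorem \ref{mainthm_chain}}

Fix $2 \leq k \leq 2n$ and set
\begin{displaymath}
w_j:=W_k(K[j],B[k-j]), \quad 0 \leq j \leq k.
\end{displaymath}
By Kubota's formula \eqref{eq_kubota}, applied inside each $E \in \I_k$, the number $w_j$ is the expectation of $\vol_j(\Pi_FK)/\kappa_j$, where $F$ is a random $j$-dimensional subspace of a random $E \in \I_k$. The law of $F$ is $\U(n)$-invariant. If $k \leq n$ or $j=1$, then $F$ is isotropic, and therefore $w_j=W_j(K)$. Moreover, $w_0=1$ and $w_k=W_k(K)$.

Theorem \ref{mainthm_hermitian} gives $w_j^2 \geq w_{j-1}w_{j+1}$. For $k=n$ this is the first assertion. By monotonicity, $w_{j+1} \leq Rw_j$ if $K \subset RB$, so the positive terms of the sequence form an initial segment. On this segment the ratios $w_j/w_{j-1}$ are non-increasing. Hence $w_j^{1/j}$ is non-increasing, which is the second assertion. For balls, equality holds.

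Suppose that $w_k^{1/k}=w_j^{1/j}>0$ for some $1 \leq j<k$. Then all ratios are equal, so $w_2=w_1^2$. It remains to show that this forces $K$ to be a ball. This is a statement in degree two, of the kind considered in \cite{abardia_wannerer}.

Let $h$ be the support function of $K$. Let $(u,v)$ be a random orthonormal pair in a random $E \in \I_k$, and set $b:=\mathbb{E}\,\omega(u,v)^2$. If $k \leq n$, then $b=0$. If $k>n$, then $E$ is unitarily equivalent to $\C^{k-n}\oplus\R^{2n-k}$, and
\begin{displaymath}
b=\frac{2(k-n)}{k(k-1)} \leq \frac{2(k-2)}{k(k-1)} \leq \frac13.
\end{displaymath}
The vector $u$ is uniformly distributed on the sphere. Given $u$, the covariance of $v$ is invariant under the stabilizer of $u$. It therefore equals $b$ on $\R iu$ and $a:=\frac{1-b}{2n-2}$ on $(\C u)^\perp$.

A planar convex body with support function $h$ has area $\frac12\int_0^{2\pi}(h^2-h'^2)\,d\theta$. Consequently,
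\begin{displaymath}
w_1=\int_{S^{2n-1}}h\,du, \qquad w_2=\int_{S^{2n-1}}\left(h^2-a|\nabla h|^2-(b-a)\langle\nabla h,iu\rangle^2\right)du.
\end{displaymath}
This holds first for smooth $h$, and then in general by approximation with convolutions over $\O(2n)$.

Write $h=\sum h_{p,q}$, where $h_{p,q}$ is the restriction of a harmonic polynomial of bidegree $(p,q)$ in $z,\bar z$. On this component the spherical Laplacian acts by $-(p+q)(p+q+2n-2)$, and the derivative in the direction $iu$ acts by $i(p-q)$. We obtain
\begin{displaymath}
w_1^2-w_2=\sum_{p+q \geq 1}(\gamma_{p,q}-1)\|h_{p,q}\|^2,
\end{displaymath}
where
\begin{displaymath}
\gamma_{p,q}=(1-b)\left(p+q+\frac{2pq}{n-1}\right)+b(p-q)^2.
\end{displaymath}
We have $\gamma_{p,q}=1$ for $p+q=1$, and $\gamma_{p,q} \geq 2(1-b)>1$ for $p+q \geq 2$. Thus $w_2=w_1^2$ implies that $h$ is the sum of a constant and a linear function, i.e. $K$ is a ball. \hfill $\square$

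\subsection{Complex subspaces}

We conclude by showing that Theorem \ref{mainthm_hermitian} does not extend to all unitary orbits. For $j=1$ this is known from \cite{abardia_wannerer}.

\begin{proposition}\label{prop_complex}
For $1 \leq j \leq n-1$, the average $\psi$ of $\phi_E$ over the complex subspaces $E \subset \C^n$ of complex dimension $j$ violates \eqref{eq_af}.
\end{proposition}

\proof
Set $m:=n-j+1 \geq 2$, and let $e_1,\ldots,e_n$ be the standard basis. In the last $2j-2$ arguments of $\psi$ we insert the segments $[0,e_l]$ and $[0,ie_l]$, $m<l \leq n$.

For almost every $E$, the intersection $E \cap \C^m$ is a complex line. By the projection formula, applied inside $E$, inserting the segments turns $\phi_E$ into a positive multiple of $\phi_{E \cap \C^m}$. The factor is invariant under $\U(m)$. On bodies in $\C^m$ we therefore obtain a positive multiple of the average over the complex lines of $\C^m$. Up to a positive factor, this is the bilinear form
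\begin{displaymath}
Q(h_1,h_2)=\int_{S^{2m-1}}\big(h_1h_2-\langle\nabla h_1,iu\rangle\langle\nabla h_2,iu\rangle\big)\,du
\end{displaymath}
on support functions.

Since $m \geq 2$, there is a smooth function $f \neq 0$ with mean zero which is invariant under multiplication by complex numbers of modulus one. For small $\epsilon \neq 0$, the function $h:=1+\epsilon f$ is a support function, and
\begin{displaymath}
Q(h,1)^2=1<1+\epsilon^2\|f\|^2=Q(h,h)\,Q(1,1).
\end{displaymath}
This contradicts \eqref{eq_af}.
\endproof

\end{document}
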